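\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\DR}{\operatorname{DR}}\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pr}{\operatorname{pr}}\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ev}{\mathrm{ev}}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\red}{\mathrm{red}}\newcommand{\vir}{\mathrm{vir}}
\newcommand{\sN}{\mathsf N}\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}\newcommand{\sS}{\mathsf S}
\newcommand{\sx}{\mathsf x}\newcommand{\sy}{\mathsf y}
\newcommand{\se}{\mathsf e}\newcommand{\spt}{\mathsf p}
\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
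\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{$\bullet$ #1}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\title[An Igusa formula for hyperelliptic threefolds]{An Igusa formula for
hyperelliptic Calabi--Yau threefolds via double ramification cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the reduced Gromov--Witten invariants of the Calabi--Yau threefolds
$(A\times E)/\ZZ_N$, where $A$ is an abelian surface with a symplectic
automorphism of order $N$ and $E$ is an elliptic curve. For $N=2$, we prove
that the partition function is a meromorphic Siegel modular form of weight
$-2$, given by a quotient of theta constants. This is the counterpart of the
Igusa cusp form formula for $K3\times E$. The proof combines a reduced
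degeneration formula, a closed formula for the double ramification classes of
abelian surfaces, and a period computation in a pencil of theta divisors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Curve counting on irregular Calabi--Yau threefolds}

\subsubsection{Hyperelliptic threefolds}
A smooth projective threefold with trivial canonical bundle and $b_1>0$ is an
abelian variety, a free quotient of $K3\times E$, or a \emph{hyperelliptic}
threefold, meaning a free quotient of an abelian variety which is not itself
abelian.

The basic examples of the last kind are obtained as follows. Let $A$ be an
abelian surface, and let $\iota$ be a group automorphism of finite order $N>1$
preserving its holomorphic $2$-form $\sigma$. Then $N\in\{2,3,4,6\}$, and
$N=2$ means that $\iota=-1$. We set
\[X=(A\times E)/\ZZ_N,\]
where the generator acts by $\iota$ on $A$ and by a translation of order $N$
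on the elliptic curve $E$. Thus $X$ is a flat $A$-bundle over $E'=E/\ZZ_N$
with monodromy $\iota$.

\subsubsection{Reduced invariants}
A curve in $X$ has a degree $d$ over $E'$ and a class
$\beta\in H_2(A,\QQ)^\iota$. We let $\M_{g,n}(X,\beta,d)$ be the space of all
connected stable maps with these data. For $\beta\neq0$, the form $\sigma$
gives a surjective cosection of the obstruction sheaf \cite{KL}, and hence a
reduced virtual class of dimension $n+1$. One dimension comes from the
translation action of $E$. As for $K3\times E$, we remove it with an incidence
condition, and define $\sN_{g,\beta,d}$ by
\[
\int_{[\M_{g,1}(X,\beta,d)]^\red}\ev^*(\pt_{E'}\cup D)
=(\beta\cdot D)\,\sN_{g,\beta,d},\qquad D\in H^2(A,\QQ)^\iota .
\]
The problem is to determine these numbers, and to find the modular form
behind them.

\subsubsection{Earlier work}
For $K3\times E$, Oberdieck and Pandharipande \cite{OP16} conjectured that the
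partition function is $-1/\chi_{10}$, where the Igusa cusp form $\chi_{10}$
is, up to a constant, the product of the squares of the ten even theta
constants of genus two. This was proved by Oberdieck--Pixton \cite{OPi18} and
Oberdieck--Shen \cite{OS}. The table places our result among the neighbouring
geometries.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|l|}
\hline
threefold & formula in all genera\\ \hline
$K3\times E$ & $-1/\chi_{10}$ \cite{OPi18,OS}\\
$(K3\times E)/\ZZ_N$ & Borcherds products, conjectured in \cite{BO}\\
abelian & conjectured in \cite{BOPY}; type $(1,1,d)$ in \cite{Ob}\\
$(A\times E)/\ZZ_2$ & theta quotient, Theorem~\ref{theo:main}\\
\hline
\end{tabular}
\end{center}

We know of no earlier formula for the series of $X$, even a conjectural one.
In physics, David, Jatkar and Sen \cite{DJS} expressed counts of dyons in
string theory on orbifolds of this kind through Siegel modular forms.

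The local input for such fibrations consists of double ramification (DR)
integrals on the fibre. For K3 surfaces, an explicit formula for these was
conjectured by van Ittersum, Oberdieck and Pixton \cite{vIOP}. For abelian
surfaces, primitive descendent invariants are computed by an algorithm
\cite{BOPY}, and the multiple cover formula of Blomme and Carocci \cite{BC}
reduces ample classes to primitive ones; see also \cite{OP26}. Summing the
series of $X$ requires a closed formula, for all ramification profiles and
with odd cohomology included.

\subsection{Strategy}

\subsubsection{Strategy I: degeneration}
We degenerate $E'$ to a cycle of rational curves, as is done in
\cite{OP16,BO} for K3 fibrations. The invariants of $X$ become intersection
numbers of DR-classes of $A$ with graphs of powers of $\iota$.

\subsubsection{Strategy II: DR-classes of an abelian surface}
On a product of elliptic curves, the DR-classes are combinations of subtori
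indexed by set partitions, and the coefficients factor over the blocks.
Mumford's theorem on zero-cycles gives a linear relation between these
coefficients. This relation determines them up to a single power series, which
we find from the Katz--Klemm--Vafa formula by an argument of Oberdieck
\cite{Ob}. The answer is written in terms of the functions of \cite{vIOP}.

\subsubsection{Strategy III: a pencil of theta divisors}
For $N=2$, the resulting graph sum only involves trees and graphs with one
cycle. The equations of the tree sum turn out to be the equations for sewing
the curves of a pencil of theta divisors out of tori with two holes. This is
the pencil studied by Barth \cite{Ba}, and both parts of the sum are expressed
by its periods. The sewing technique is classical \cite{Ya}, and the idea
that counts of this type come from a curve of genus two is familiar in physics
\cite{DG}.

\subsection{Results}
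Throughout, $z=iu$, $p=e^z$, $t=e^\tau$, and
\[
\Theta(v)=(e^{v/2}-e^{-v/2})\prod_{k\ge1}
\frac{(1-t^ke^v)(1-t^ke^{-v})}{(1-t^k)^2}.
\]

\subsubsection{The partition function in order two}
Let $N=2$. For $\beta$ primitive and effective with $\beta^2=2h$, the
invariant only depends on $(g,h,d)$, and we denote it by $\sN_{g,h,d}$. We set
\[
Z=\prod_{n\ge1}\Big(\frac{1+q^n}{1-q^n}\Big)^8
\sum_{g,h,d\ge0}\sN_{g,h,d}\,u^{2g-2}t^hq^d .
\]
The first factor is the series of Lefschetz numbers of $-1$ on the Hilbert
schemes of points of $A$. For
$\delta=(\delta',\delta'')\in\{0,1\}^2\times\{0,1\}^2$ with
$\delta'\cdot\delta''$ even, let
\[
\theta_\delta=\sum_{n\in\ZZ^2+\delta'/2}
e^{\pi i\,n\cdot\delta''}\,t^{n_1^2/2}p^{n_1n_2}q^{n_2^2/2}.
\]
These are the ten even theta constants. Four have $\delta'_2=1$ and six have
$\delta'_2=0$.

\begin{theom}[\textbf{\ref{theo:main}, Igusa formula}]
For $X=(A\times E)/\ZZ_2$ we have
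\[
Z=-\frac{\prod_{\delta'_2=1}\theta_\delta^2}{\prod_{\delta'_2=0}\theta_\delta^2}.
\]
For every effective $\beta\ne0$, we have
$\sN_{g,\beta,d}=\sum_{k|\beta}k^{2g-3}\,\sN_{g,\beta^2/2k^2,d}$.
\end{theom}

\subsubsection{DR-classes of abelian surfaces}
A tuple $a=(a_1,\dots,a_n)$ of non-zero integers is \emph{balanced} if its sum
is zero. For an effective class $\beta\neq 0$ on $A$, we set
\[
R_\beta(a)=\sum_{g\ge1}(-1)^{g-1}z^{2g-2+n}\,
\ev_*\big(\DR_g(a)\cap[\M_{g,n}(A,\beta)]^\red\big)\in H_{2n}(A^n,\QQ)[[z]].
\]
Take $A=E_1\times E_2$ and $\beta_h=[E_1]+h[E_2]$, and let $(x_i,y_i)$ and $y$
be the coordinates on $A^n\times E_2$. Given a set partition $\pi$ of
$\{1,\dots,n\}$, consider the $n+1$ homomorphisms
\begin{equation}\label{eq:L}
x_i-x_j\ \ (i,j\text{ consecutive in a block}),\qquad
\sum_{i\in S}a_i(y_i-y)\ \ (S\in\pi),\qquad \sum_{i=1}^n a_ix_i .
\end{equation}
Pull back the point class along each of them, multiply, and push forward to
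$A^n$. We call the result $L_\pi\in H_{2n}(A^n)$.

\begin{theom}[\textbf{\ref{theo:DR}, DR-classes}]
We have
\[\sum_{h\ge0}t^hR_{\beta_h}(a)=\sum_\pi L_\pi\prod_{S\in\pi}T(a_S),\]
where $a_S=(a_i)_{i\in S}$ and $T$ is the explicit family of series given by
Lemma~\ref{lem:W} for $F=\partial_\tau^2\Theta(z)/\Theta(z)$.
\end{theom}

Together with Propositions~\ref{prop:trace} and~\ref{prop:imprim}, this
expresses $\sN_{g,\beta,d}$ as an explicit finite sum, for every $N$, every
genus and every class with $\beta\neq0$.

\subsubsection{Illustration}
With $\wp=z^{-2}+\cdots$ the Weierstrass function, the expansion begins
\[Z=-16\,\Theta(z)^2q-384\,\wp(z)\Theta(z)^4q^2+\cdots.\]
For instance, $\sN_{3,h,1}=32\sum_{k|h}k$ for $h\geq1$.

\subsection{Future directions}
For $N=3,4,6$ we obtain the explicit sum, but we do not identify it with a
Siegel modular form, and we make no comparison with the forms of \cite{DJS}.
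We also leave open the refinement by torsion classes in $H_2(X,\ZZ)$ and the
Donaldson--Thomas version.

\subsection{Plan of the paper}
\begin{itemize}
\item[$\circ$] Section~\ref{sec:alg} is purely algebraic. It constructs and
characterizes the series $T$.
\item[$\circ$] Section~\ref{sec:deg} expresses the invariants of $X$ through
the classes $R_\beta(a)$, which are computed in Section~\ref{sec:DR}.
\item[$\circ$] Section~\ref{sec:graph} writes $Z$ as a graph sum,
Section~\ref{sec:pencil} turns this sum into periods, and
Section~\ref{sec:main} evaluates the periods.
\end{itemize}

\section{A potential and its characterization}\label{sec:alg}

Let $\KK=\QQ((z))$. A dot denotes $\partial_\tau=t\partial_t$, and the
subscripts $m,n,k$ of the functions and variables below run over the non-zero
integers.

\subsection{The potential}
Fix any $F\in t\KK[[t]]$. Following \cite{vIOP}, define $\varphi_m$ by
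\[\ddot\varphi_m=m^2F\varphi_m,\qquad\varphi_m=p^{m/2}-p^{-m/2}+O(t).\]
With an extra variable $\rho$, put $\alpha_m=\varphi_me^{m\rho}/m$ and
$\eta_m=\dot\varphi_me^{m\rho}/m^2$, so that $\dot\alpha_m=m\eta_m$ and
$\dot\eta_m=mF\alpha_m$. Define $H_{mn}=O(t)$ by the first of the equations
\begin{equation}\label{eq:H}
\dot H_{mn}=F\alpha_m\alpha_n+\eta_m\eta_n,\qquad
\partial_\rho H_{mn}=(m+n)H_{mn}=\alpha_m\eta_n+\eta_m\alpha_n .
\end{equation}
The second one is checked by applying $\partial_\tau$. In the notation of
\cite{vIOP}, $H_{mn}=\varphi_{m,n}e^{(m+n)\rho}/m^2n^2$.

Let $\sy_m$ be formal variables. We define series $\hat\tau,\hat\rho$ in
these variables by
\begin{equation}\label{eq:change}
\tau=\hat\tau-\sum_m\sy_m\hat\alpha_m,\qquad
\rho=\hat\rho-\sum_m\sy_m\hat\eta_m,
\end{equation}
where a hat on a function means evaluation at $(\hat\tau,\hat\rho)$. Put
$\fb=1-\sum m\sy_m\hat\eta_m$ and $\fc=\sum m\sy_m\hat\alpha_m$. The Jacobian
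of $(\hat\tau,\hat\rho)\mapsto(\tau,\rho)$ is $J=\fb^2-\hat F\fc^2$. Writing
$\partial_k=\partial/\partial\sy_k$ at fixed $(\tau,\rho)$, we have
\begin{equation}\label{eq:jac}
J\partial_\rho\hat\tau=\fc,\quad J\partial_\rho\hat\rho=\fb,\quad
J\partial_k\hat\tau=\fb\hat\alpha_k+\fc\hat\eta_k,\quad
J\partial_k\hat\rho=\hat F\fc\hat\alpha_k+\fb\hat\eta_k .
\end{equation}

\begin{lem}\label{lem:W}
There is a unique family of series $T_F(m_1,\dots,m_r)\in\KK[[t]]$, symmetric
in the $m_i$, such that $T_F(m)=\varphi_m/m^3$ and the potential
\[
W(\sy;\tau,\rho)=\sum_{r\ge1}\frac1{r!}\sum_{m_1,\dots,m_r}
T_F(m_1,\dots,m_r)\prod_i\sy_{m_i}e^{m_i\rho}
\]
satisfies $\partial_m\partial_nW=\hat H_{mn}$. Moreover, with
$W_m=\partial_mW$,
\begin{equation}\label{eq:W}
\partial_\rho W_m=\frac{\hat\alpha_m}{m},\qquad
m^2W_m=\hat\alpha_m-\sum_nmn\hat H_{mn}\sy_n,\qquad
\partial_\rho^2W=\hat\tau-\tau .
\end{equation}
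\end{lem}

\begin{proof}
By \eqref{eq:H} and \eqref{eq:jac}, with hats omitted on the right,
\begin{align*}
J\partial_k\hat H_{mn}&=(F\alpha_m\alpha_n+\eta_m\eta_n)(\fb\alpha_k+\fc\eta_k)
+(\alpha_m\eta_n+\eta_m\alpha_n)(F\fc\alpha_k+\fb\eta_k),\\
J\partial_\rho\hat H_{mn}&=\fc(F\alpha_m\alpha_n+\eta_m\eta_n)
+\fb(\alpha_m\eta_n+\eta_m\alpha_n).
\end{align*}
The first expression is symmetric in $m,n,k$. Also, $e^{-(m+n)\rho}\hat H_{mn}$
depends on $\sy$ and $\rho$ only through the $\sy_ke^{k\rho}$. Hence $W$
exists and has the stated form.

The second expression equals $J\partial_n\hat\alpha_m/m$. This gives the first
identity in \eqref{eq:W}, as it holds at $\sy=0$. The next identity follows
from $\partial_\rho W_m=mW_m+\sum n\sy_n\hat H_{mn}$. The last one follows
from $\partial_\rho\hat\alpha_k/k=\partial_k\hat\tau$.
\end{proof}

\subsection{The divisor relation}
Let $T$ be any symmetric family with values in $\KK[[t]]$, let $a$ be balanced,
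and write $b_S=\sum_{i\in S}a_i$. For subsets $P,Q\subset\{1,\dots,n\}$ of the
same size $r$, we set
\begin{equation}\label{eq:bracket}
\br{P,Q}=\prod_{j\notin Q}a_j^2\sum_{|\pi|=n-r+1}
b_\pi(P)^2\,b_\pi(Q)^2\prod_{S\in\pi}T(a_S).
\end{equation}
At least one block of $\pi$ lies in $P$. We put $b_\pi(P)=b_S$ if $S$ is the
only such block, and $b_\pi(P)=0$ if there are several. The \emph{divisor
relation} is the following set of equations, for all $a$ and all $P,Q$ with
$|P|=|Q|+1$:
\begin{equation}\label{eq:div}
\sum_{i\notin Q}a_i\br{P,Q\cup i}
=\partial_\tau\sum_{i\in P}a_i\br{P\setminus i,Q}.
\end{equation}

\begin{prop}\label{prop:exist}
For every $F$, the family $T_F$ satisfies the divisor relation.
\end{prop}

\begin{proof}
Give an index of weight $m$ the variable $\sy_m$, $\se_m$, $\spt_m$ or $\sx_m$
according to whether it lies in both $P$ and $Q$, only in $P$, only in $Q$, or
in neither. Let $D_\se=\sum m^2\se_m\partial_m$ and
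$D_\spt=\sum\spt_m\partial_m$. In a non-zero term of \eqref{eq:bracket}, each
block has at most one element outside $P$ and at most one outside $Q$. So the
exponential generating series of the $t^h$-coefficients of the brackets is
\[
\mathrm{CT}\Big[\big(\partial_\rho^4W+D_\se\partial^2_\rho W\cdot
D_\spt\partial_\rho^2W\big)e^{\mathcal A-h\tau}\Big],\qquad
\mathcal A=\sum m^2\sx_mW_m+D_\se D_\spt W,
\]
where $\mathrm{CT}$ is the constant term in $e^\tau$ and $e^\rho$.

By \eqref{eq:W} and an integration by parts in $\rho$, the prefactor can be
replaced by
$D_\se\hat\tau\,D_\spt\hat\tau-\partial_\rho\hat\tau\,\partial_\rho\mathcal A$.
We then take $(\hat\tau,\hat\rho)$ as variables, which multiplies the integrand
by $J$. The formulas above give
\[J\,\partial_m\hat\tau\,\partial_n\hat\tau-\fc\,\partial_\rho\hat H_{mn}
=\hat\alpha_m\hat\alpha_n.\]
For a symmetric matrix $M$, put
$\mathcal Q(M)=\sum M_{mn}(m^2\se_m\spt_n-mn\,\sx_m\sy_n)$. The series becomes
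\[
\mathrm{CT}\Big[\mathcal Q(\alpha_m\alpha_n)
\exp\Big(\mathcal Q(H)+\sum(\sx_m+h\sy_m)\alpha_m-h\tau\Big)\Big].
\]
Relation \eqref{eq:div} says that it is killed by the derivation
\[\se_m\mapsto0,\quad\sy_m\mapsto m\se_m,\quad\sx_m\mapsto-hm\se_m,\quad
\spt_m\mapsto m(\sx_m-h\sy_m).\]
This derivation kills $\sx_m+h\sy_m$ and every $\mathcal Q(M)$.
\end{proof}

\subsection{Uniqueness}
Write $\psi_m=(p^{m/2}-p^{-m/2})/m$.

\begin{prop}\label{prop:unique}
Let $T$ be a symmetric family with $T(-m)=T(m)$, and let $c\in\KK[[t]]$.
Assume that modulo $t$ we have $c=1$, $T(m)=\psi_m/m^2$, and $T=0$ in two or
more variables. If the series $c\br{P,Q}$ satisfy the divisor relation, then
$c=1$ and $T=T_F$ for some $F$.
\end{prop}

\begin{proof}
Assume that $T\equiv T_F$ and $c\equiv1$ modulo $t^h$, where $h\ge1$. We show
that, after changing the $t^h$-coefficient of $F$, this holds modulo
$t^{h+1}$.

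Let $c_h$ be the $t^h$-coefficient of $c$, and write that of $(T-T_F)(a_S)$ as
$h^{|S|}\epsilon(a_S)\prod_{i\in S}\psi_{a_i}$. Adding $\lambda t^h$ to $F$
adds $\lambda\psi_1^2t^h/h+O(t^{h+1})$ to $T_F(1,1)$. So we may assume that
$\epsilon(1,1)=0$.

By Proposition~\ref{prop:exist}, the difference of the two systems of brackets
satisfies \eqref{eq:div}. Its $t^h$-coefficient is the first variation of
$c\br{P,Q}$ at $t=0$. Up to the common factor $\prod\psi_{a_i}$, it equals
\begin{gather}
h^r\prod_{j\in Q}a_j^{-2}\sum_{|S|=r}\epsilon(a_S)\,b_S(P)^2b_S(Q)^2
\prod_{i\in S}a_i^2\qquad\text{if }r\ge2,\label{eq:var}\\
a_i^2\Big(c_h+h\sum_{l}a_l^2\epsilon(a_l)\Big)\qquad\text{if }P=\{i\}.
\label{eq:var1}
\end{gather}
Here $b_S(P)$ is $b_\pi(P)$ for the partition into $S$ and singletons. It
equals $a_i$ if $P\setminus S=\{i\}$, and $0$ if $|P\setminus S|\ge2$. Thus
\eqref{eq:var} vanishes when $|P\setminus Q|\ge3$. When $|P\setminus Q|=2$, a
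contributing $S$ consists of $P\cap Q$, one element of $P\setminus Q$ and one
of $Q\setminus P$. The factor following $\epsilon(a_S)$ is then
$\prod_{i\in P\cup Q}a_i^2$.

\step{Step 1: two or more variables.}
Apply \eqref{eq:div} to $P=K\sqcup\{1,2,3\}$ and $Q=K\sqcup\{4,5\}$. The
weights on $P\cup Q$ are arbitrary, since one more index can restore the
balance. Only $i\in\{1,2,3\}$ contribute on either side. Taking $a_4=a_5$, we
obtain, for any non-empty tuple $e=(a_K,a_4)$,
\[
\sum_{i\ne j\in\{1,2,3\}}\frac1{a_i}
\big(\epsilon(e,a_i,a_j)-\epsilon(e,a_j)\big)=0 .
\]
The choices $(a_1,a_2,a_3)=(m,m,m)$ and $(m,m,n)$ give in turn
\[
\epsilon(e,m,m)=\epsilon(e,m),\qquad
(m+n)\,\epsilon(e,m,n)=m\,\epsilon(e,m)+n\,\epsilon(e,n).
\]
Take $e=(n)$ in the first equation and $e=(m)$ in the second. This gives
$\epsilon(m,n)=\epsilon(m,m)$. By symmetry $\epsilon(m,n)$ is constant, hence
zero. Any longer tuple has two entries of the same sign, so the second
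equation gives $\epsilon=0$ on it by induction.

\step{Step 2: one variable.}
Let $n\ge3$, and order $a$ so that $a_1+a_2\neq0$. Apply \eqref{eq:div} to
$P=\{1,2\}$ and $Q=\{1\}$. By Step 1 and \eqref{eq:var1}, we get
$c_h+h\sum a_l^2\epsilon(a_l)=0$. Appending $(m,-m)$ to $a$ gives
$\epsilon(m)+\epsilon(-m)=0$. Since $\epsilon(m)$ is even, it vanishes, and so
does $c_h$.
\end{proof}

\section{Reduced degeneration formula}\label{sec:deg}

\subsection{Recollections on the DR-cycle}
A line bundle $\cL$ of degree $0$ on a family of prestable curves of genus $g$
defines an operational class $\DR(\cL)$ of codimension $g$ on the base
\cite{BHPSS}. We have $\DR(\cO(\sum a_ip_i))=\DR_g(a)$ and
$\DR(\cO)=(-1)^g\lambda_g$. We use three properties.
\begin{enumerate}
\item[(D1)] The class is supported on a closed subset of the base. Over each
point of this subset there are integers $w_q$, attached to the branches $q$ of
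the nodes and opposite on the two branches of a node, such that
$\cL\cong\cO(\sum w_qq)$ on the normalization.
\item[(D2)] The class does not change if $\cL$ is inverted, tensored with a
line bundle from the base, or twisted by one side of a separating node.
\item[(D3)] Suppose that the curves are glued from $C_1$ and $C_2$ at one point
$r$, and that $\deg\cL|_{C_1}=b$. Then
$\DR(\cL)=\DR(\cL|_{C_1}(-br))\,\DR(\cL|_{C_2}(br))$.
\end{enumerate}
The first comes from the construction, and the second is among the invariance
properties of \cite{BHPSS}. The third follows from the formula proved there,
since Pixton's class is multiplicative along a separating node and vanishes in
codimension greater than the genus.

\subsection{The invariants as a twisted trace}
Let $\Gamma_l\subset A\times A$ be the graph of $\iota^l$.

\begin{prop}\label{prop:trace}
For every $N$ and every $\beta\ne0$, the series
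$\sum_{g,d}\sN_{g,\beta,d}u^{2g-2}q^d$ equals
\[
\sum_{\beta'}\sum_{k\ge1}\frac1{k!}\sum_{m,l\in\ZZ_{>0}^k}\
\prod_{j=1}^k\big(-m_jq^{m_jl_j}\big)\
R_{\beta'}(m_1,-m_1,\dots,m_k,-m_k)\cdot
(\Gamma_{l_1}\times\dots\times\Gamma_{l_k}),
\]
where $\beta'$ runs over the finitely many effective classes on $A$ whose
$\iota$-average is $\beta$.
\end{prop}

\begin{proof}
Degenerate $E\to E'$ to an \'etale cover of a cycle of two rational curves.
Then $X$ degenerates to two copies of $A\times\PP^1$, glued once by the
identity and once by $\iota$. We send the marking to the first copy.

The form $\sigma$ extends to the family, and so does the cosection. On the
locus indexed by a degeneration graph, the cosection is the sum of those of the
vertices. The cosection of a vertex is surjective if the vertex has a non-zero
class in $A$, and is zero otherwise. Hence the degeneration formula \cite{Li}
holds in its usual reduced form, as in \cite{MPT,OP16,BO}. Namely, a graph with
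two vertices of non-zero class has a second surjective cosection and
contributes $0$. In the remaining graphs, the unique vertex $v$ of non-zero
class $\beta'$ carries its reduced class.

An unmarked vertex contributes $0$ unless it is a \emph{cylinder}, that is, a
cover of a line $\{\pt\}\times\PP^1$ of genus $0$ with two ends. Indeed, its
class is otherwise pulled back from the rubber space, and its evaluation maps
factor through that space. Therefore $v$ carries the marking, and the rest of
the graph consists of $k$ chains of cylinders from $v$ to itself.

A chain of weight $m$ going $l$ times around the cycle has degree $ml$ and
imposes the condition $\Gamma_l$. It has one more node than it has cylinders,
so its multiplicity is $m$. By rigidification \cite{MP}, the marking turns the
class of $v$ into $\beta\cdot D$ times the rubber class. By the product formula
\cite{LQ}, the latter is the DR-cycle capped with the reduced class of $A$.
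Each chain raises the genus by one, and $u^2=-z^2$ accounts for the signs.

For $k=0$, the contribution is an integral of $\lambda_g$ on
$\M_{g,1}(A,\beta')$. It vanishes, because a holomorphic $1$-form $\omega$ with
$\int_{\beta'}\omega\wedge\bar\omega\ne0$ gives a nowhere vanishing section of
the Hodge bundle.
\end{proof}

\section{Double ramification classes of abelian surfaces}\label{sec:DR}

By deformation invariance \cite{BOPY}, the primitive classes are covered by the
classes $\beta_h$ on $A=E_1\times E_2$. We take $E_1$ and $E_2$ non-isogenous,
and write $R(a)=\sum_ht^hR_{\beta_h}(a)$.

\subsection{Product structure}

\begin{prop}\label{prop:factor}
There are a series $c=1+\cdots$ and a symmetric family $T$, with values in
$\QQ[[z,t]]$ and with $T(m)=T(-m)=z/m^2+\cdots$, such that for all balanced $a$
\[R(a)=c\sum_\pi L_\pi\prod_{S\in\pi}T(a_S).\]
\end{prop}

\begin{proof}
\step{Step 1: support.}
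A stable map $f$ of class $\beta_h$ has a unique \emph{main component}, which
maps isomorphically to some $E_1\times\{y\}$. The rest of the curve is a union
of connected \emph{tails}, each attached at one node and mapped to a fibre
$\{x\}\times E_2$. The height $y$ is the $E_2$-part of $\cO(f_*C)\in\Pic(A)$,
so it is a morphism on the moduli space.

Let $\Lambda$ vary in $\Pic^0(E_1)$, and consider
\[\DR\Big(\cO\big(\textstyle\sum a_ip_i\big)\otimes f^*\Lambda^{-1}\Big)\cap
\big([\M_{g,n}(A,\beta_h)]^\red\times[\Pic^0(E_1)]\big).\]
Push this class to $A^n\times E_2$ by $(\ev,y)$, and sum over $g$ and $h$ with
the same weights as in $R(a)$. We obtain a class $\widetilde R$ of dimension
$n+1$.

On the support, we sum the relations (D1) over a tail, and then over the whole
curve. This gives $\sum_{i\in S}a_i(y_i-y)=0$ for the set $S$ of markings of
any tail, and $\Lambda=\cO(\sum a_ix_i)$. By the second relation, $R(a)$ is
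obtained from $\widetilde R$ by intersecting with $\{\sum a_ix_i=0\}$ and
pushing forward to $A^n$. By the first, $\widetilde R$ is supported on the
union of the subgroups $\widetilde L_\pi$ cut out by the first two sets of
homomorphisms in \eqref{eq:L}.

Each $\widetilde L_\pi$ has dimension $n+1$, its components are translates of
each other, and distinct $\widetilde L_\pi$ have no common component. So
$\widetilde R$ is a well-defined cycle, and its part on $\widetilde L_\pi$ is
homologous to $c_\pi[\widetilde L_\pi]$ for some series $c_\pi$. Thus
$R(a)=\sum c_\pi L_\pi$.

\step{Step 2: isolating a coefficient.}
Fix $\pi$, with $k$ blocks, and choose a \emph{leader} $j(S)$ in each block.
Prescribe general values for $y$, for the $x_j$ of the leaders, and for the
$y_i$ of all other markings. These conditions meet $\widetilde L_{\pi'}$ only
if every block of $\pi'$ has exactly one leader. They then meet it
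transversally in $\prod a_{j(S)}^2$ points. Hence $c_\pi\prod a_{j(S)}^2$ is
the contribution of the open and closed part of the constrained support on
which $x_i=x_{j(S)}$ for all $i\in S\in\pi$.

\step{Step 3: degeneration.}
Degenerate $A$ to the normal cone of the $k$ fibres prescribed for the leaders,
and send each leader to a general fibre of its own bubble $\PP^1\times E_2$. In
the special fibre, the horizontal components still have height $y$. The
relation of Step 1 holds for each tail attached to them. So on the constrained
support, in every fibre of the family, each non-leader lies on the tail of a
leader.

The decomposition of Step 2 therefore extends to the family. The limit of our
part consists of those terms of the degeneration formula in which the markings
of each block lie on the bubble of its leader. In this formula the reduced
class is carried by $A$; see \cite[Section 3.4]{BOPY} and
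\cite[Appendix A]{BB}. Each bubble is attached at one separating node, whose
evaluation is $y$. By (D3) we obtain
\begin{equation}\label{eq:split}
c_\pi\prod_Sa_{j(S)}^2=C_k\prod_SV_{j(S)}(a_S),
\end{equation}
with the following factors. The bubble gives
\[
V_j(a_S)=\sum_{g,h}(-1)^gz^{2g+|S|}t^h\int
\DR\Big(\cO\big(\sum_{i\in S}a_ip_i-b_Sr\big)\Big)\,
\ev_j^*\pt_{\PP^1}\ \ev_r^*\pt_{E_2}\prod_{i\in S\setminus j}\ev_i^*\pt_{E_2},
\]
where we integrate over maps of degree $(1,h)$ to $\PP^1\times E_2$ relative to
a fibre, with relative marking $r$. The factor $C_k$ is the series, with
weights $(-1)^{g-1}z^{2g-2}t^h$, of the integrals of
\[\DR\Big(\cO\big(\textstyle\sum_Sb_Sr_S\big)\otimes f^*\Lambda^{-1}\Big)\cup y^*\pt\]
over $\Pic^0(E_1)$ times the reduced class of $A$ relative to the $k$ fibres.

The bundle $\cO(r_S)$ differs from the pull-back of $\cO_{E_1}(x_{j(S)})$ by
twists at separating nodes. By (D2) and a translation of $\Lambda$, the series
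$C_k$ does not depend on the $b_S$. Put $c=C_0$, and let $V_\emptyset=1+\cdots$
be the series of an unmarked bubble. The same degeneration without markings
gives $c=C_kV_\emptyset^k$. So the proposition holds with
\[T(a_S)=\frac{V_j(a_S)}{a_j^2\,V_\emptyset}.\]
The leading term of $T(m)$ comes from a single line, and $T(m)$ is even by
(D2). Finally, $T(a_S)$ does not depend on $j$, because $c_\pi$ does not. To
see this, take for $\pi$ the block $S$, completed by a singleton if $b_S\ne0$.
\end{proof}

\subsection{Constraints}
Let $\omega_1,\omega_2\in H^2(A)$ be the pull-backs of the point classes of
$E_1$ and $E_2$. We use the following fact several times. If $r$ homomorphisms
$E^r\to E$ have integer matrix $M$, the pull-backs of the point class along
them have intersection number $(\det M)^2$. Applied to \eqref{eq:L}, it gives
\begin{equation}\label{eq:pair}
R(a)\cdot\prod_{i\notin P}\omega_1^{(i)}\prod_{i\in Q}\omega_2^{(i)}=c\br{P,Q},
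\end{equation}
where $(i)$ denotes the pull-back from the $i$th factor. Indeed, the
determinant for $E_1$ is $\pm b_\pi(P)$, and the one for $E_2$ is
$\pm b_\pi(Q)\prod_{j\notin Q}a_j$.

\begin{lem}\label{lem:constraints}
The pair $(c,T)$ satisfies the assumptions of Proposition~\ref{prop:unique}.
\end{lem}

\begin{proof}
In the class $k[E_1]$, the reduced class is
$(-1)^{g-1}\lambda_{g-1}\cap[\M_{g,n}(E_1,k)]^\vir\times[E_2]$. Oberdieck and
Pixton \cite[Section 6]{OPi23} proved that
\begin{equation}\label{eq:OP}
\sum_gz^{2g-2+n}\int_{[\M_{g,n}(E_1,k)]^\vir}\lambda_{g-1}\DR_g(a)
\prod_{i\ge2}\ev_i^*\pt
=a_1^2\sum_{j|k}\frac{(k/j)^{n-2}}{j}\prod_i\psi_{a_i}(jz).
\end{equation}
For $h=0$, all $y_i$ equal $y$, so only the partition into singletons occurs.
Hence $T\equiv0$ modulo $t$ in two or more variables. By \eqref{eq:OP} for
$k=1$, we have $c\prod a_i^2T(a_i)\equiv\prod\psi_{a_i}$. Appending $(m,-m)$ to
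$a$ and using the leading term of $T(m)$, we get $m^2T(m)\equiv\psi_m$, and
then $c\equiv1$. In particular, the divisor relation holds modulo $t$, by
Proposition~\ref{prop:exist}.

Let $h\ge1$, and let $A'$ be any deformation of the polarized surface
$(A,\beta_h)$. By (D1), the class $R_{\beta_h}(a)$ of $A'$ is represented by a
cycle on which $\sum a_i[f(p_i)]$ vanishes in $\mathrm{CH}_0(A')$. By Mumford's
theorem \cite{Mu69}, the form $\sum a_i\sigma_{A'}^{(i)}$ pulls back to zero on
any smooth variety mapping to this locus. So
\[\sum_ia_iD^{(i)}\cap R_{\beta_h}(a)=0\]
for $D=\sigma_{A'}$. These periods fill an open subset of a non-degenerate
quadric in $\beta_h^\perp\subset H^2(A,\CC)$, and thus span $\beta_h^\perp$.
Taking $D=\omega_2-h\omega_1$ and using \eqref{eq:pair}, we get the
$t^h$-coefficient of \eqref{eq:div}.
\end{proof}

\subsection{The formula}

\begin{theo}\label{theo:DR}
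We have $R(a)=\sum_\pi L_\pi\prod_{S\in\pi}T_F(a_S)$, where
$F=\ddot\Theta(z)/\Theta(z)$.
\end{theo}

\begin{proof}
By Lemma~\ref{lem:constraints} and Proposition~\ref{prop:unique}, the formula
holds for some $F$. Since $F=\ddot\varphi_1/\varphi_1$ and $\varphi_1=T(1)$, it
remains to show that $T(1)=\Theta(z)$. We argue as in \cite[Section 2]{Ob}.

Take an elliptic K3 surface with section $B$ and fibre class $\mathsf f$, and
let $\Delta=t\prod(1-t^k)^{24}$. The reduced invariants in the classes
$B+h\mathsf f$ satisfy
\[
\sum_{g,h}u^{2g}t^{h-1}\int(-1)^g\lambda_g=\frac{z^2}{\Theta(z)^2\Delta},\qquad
\sum_{g,h}u^{2g}t^{h-1}\int\DR_g(1,-1)\,\ev_1^*\mathsf f\ \ev_2^*\mathsf f
=\frac1\Delta .
\]
The first is the Katz--Klemm--Vafa formula \cite{MPT}. The second is the rubber
form of the case $(m,n)=(0,1)$ of \cite[Theorem 2]{Ob}.

Degenerate to the normal cone of two smooth fibres, with one marking on each
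bubble in the second series. The relative markings $r_1,r_2$ on the K3 side map
to the section, so the bubbles are those of \eqref{eq:split}. The two fibres
are linearly equivalent, so $\DR(\cO(r_1-r_2))=\DR(\cO)$ by (D2). The K3 side
therefore gives the same factor $C$ in both series, which equal
$CV_\emptyset^2$ and $CV_1(1)^2/z^2$. Dividing, we get $T(1)^2=\Theta(z)^2$,
and the leading term fixes the sign.
\end{proof}

From now on, $F=\ddot\Theta(z)/\Theta(z)$ and $T=T_F$.

\subsection{Imprimitive classes}

\begin{prop}\label{prop:imprim}
Let $\beta$ be effective with $\beta^2>0$. For $k|\beta$, choose
$\phi_k\in SL(H_1(A,\CC))$ sending $\beta/k$ to a primitive integral class.
Then
\[R_\beta(a)=\sum_{k|\beta}\frac1k\,\phi_k^{-1}R_{\phi_k(\beta/k)}(a)\big|_{z\mapsto kz},\]
where the classes on the right are defined by deformation. For an elliptic curve
$E_1\subset A$, we have
\[R_{k[E_1]}(a)=\sum_{j|k}\frac{(k/j)^{n-2}}{j}\,R_{[E_1]}(a)\big|_{z\mapsto jz}.\]
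\end{prop}

\begin{proof}
The multiple cover formula of \cite{BC} states that the reduced
Gromov--Witten cycle in $H^*(\M_{g,n})$ of class $\beta$, with an insertion of
complex degree $e$, is the sum over $k|\beta$ of $k^{2g-3+e}$ times the cycle
of class $\phi_k(\beta/k)$ with the transported insertion. We take $e=n$ and
integrate against $\DR_g(a)$.

In the second case, the class is supported on the subgroup of $A^n$ where all
points lie on one translate of $E_1$ and $\sum a_if(p_i)=0$. This subgroup has
dimension $n$, so the class is a multiple of its fundamental class. The
multiple is given by \eqref{eq:OP}.
\end{proof}

\section{The partition function as a graph sum}\label{sec:graph}

From now on $N=2$. We insert Theorem~\ref{theo:DR} into
Proposition~\ref{prop:trace}.

\subsection{Graphs and multiplicities}
A partition $\pi$ of the $2k$ markings defines a graph $G$, possibly
disconnected, whose vertices are the blocks. Its $k$ edges have half-edges of
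weights $m_e$ and $-m_e$, and a length $l_e\ge1$. We set
\[
\mathrm{wt}(G)=\frac1{|\mathrm{Aut}\,G|}\prod_vT(a_v)
\prod_e\big(-m_e^3\,q^{m_el_e}\big).
\]
A cycle is \emph{odd} if its total length is odd. A \emph{colouring} of a tree
is a choice of signs $\varepsilon_v$ on the vertices, which change exactly
along the edges of odd length. Each tree has two opposite colourings.

\begin{lem}\label{lem:mult}
The graph $G$ contributes to $\sum\sN_{g,h,d}u^{2g-2}t^hq^d$ only if one of its
components is a tree and each of the $r\geq0$ others has exactly one cycle,
which is odd. Its contribution is then
\[16^r\Big(\sum_{v\in\text{\rm tree}}\varepsilon_vb_v\Big)^4\mathrm{wt}(G).\]
\end{lem}

\begin{proof}
We compute $L_\pi\cdot\prod\Gamma_{l_e}$. For $E_1$, there is one unknown $x_v$
per vertex. The equations are $\sum b_vx_v=0$, and $x_v-(-1)^{l_e}x_{v'}=0$ for
each edge $e$ with positive half-edge at $v$ and negative half-edge at $v'$.
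So $G$ must have $k+1$ vertices. Let $M$ be the matrix of this system.

For $E_2$, the unknowns are $y$ and one $y_e$ per edge, and there is one
equation per vertex. The matrix is the transpose of $M$, with columns
multiplied by $-1$ and by the $m_e$. Thus the intersection number is
$(\det M)^4\prod m_e^2$.

If $\det M\ne0$, no component has more edges than vertices. So one component is
a tree and the others have one cycle each. A cycle of length $l$ gives a factor
$\pm(1-(-1)^l)$ in $\det M$. The edge equations of the tree are solved by
$x_v=\varepsilon_vx$, which leaves the factor $\pm\sum\varepsilon_vb_v$.
\end{proof}

\subsection{Trees and cycles}
Let $s$ be a parameter. The equations
\begin{equation}\label{eq:tree}
\sy^\pm_m=q^{|m|}\big(\sy_m^\mp-|m|^3\,W_{-m}(\sy^\mp;\tau,\mp s)\big)
\end{equation}
have a unique solution in power series in $q$. We define
$U(s)=(\partial_\rho W)(\sy^+;\tau,s)$. At $s=0$ we have $\sy^+=\sy^-$.
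Evaluating $\hat H$ there, we also define
\begin{equation}\label{eq:det}
\cD(\zeta)=\det\Big(\delta_{mn}-\zeta^{-\sgn m}q^{|m|}
\big(\delta_{mn}-|m|^3\hat H_{-m,n}\big)\Big)_{m,n\ne0}.
\end{equation}
This determinant converges $q$-adically.

\begin{prop}\label{prop:graph}
We have $Z=\big(\cD(-1)/\cD(1)\big)^4\,U'''(0)$.
\end{prop}

\begin{proof}
Let $\mathcal F(s)$ be the sum over coloured trees of
$\mathrm{wt}(G)\exp(s\sum\varepsilon_vb_v)$. The tree in Lemma~\ref{lem:mult}
contributes $\mathcal F''''(0)/2$. Let $\sy_m^\pm$ be the sum over all branches
which can be attached to a half-edge of weight $m$ at a vertex of colour $\pm$.
Removing the first edge of a branch gives
\[\sy_m^\pm=-|m|^3\sum_{l\ge1}q^{|m|l}\,
W_{-m}\big(\sy^{\pm(-1)^l};\tau,\pm(-1)^ls\big),\]
which is equivalent to \eqref{eq:tree}. So $U$ is the sum over coloured trees
rooted at a vertex $v$ of colour $+$, with an extra factor $b_v$. Since
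$\sum_vb_v=0$, we get $\mathcal F'=2U$.

A connected graph with one cycle is a cycle with branches attached, and each
vertex of the cycle contributes $\partial_m\partial_nW=\hat H_{mn}$. Weight a
cycle of length $l$ by $\zeta^l$, where $\zeta=\pm1$. The sum over such graphs
is then $-\frac12\log\det(1-K_\zeta)$, with
\[(K_\zeta)_{mn}=-|m|^3\frac{\zeta q^{|m|}}{1-\zeta q^{|m|}}\,\hat H_{-m,n}.\]
The odd cycles give half the difference of the values at $1$ and $-1$. So the
other components in Lemma~\ref{lem:mult} contribute
$\det(1-K_{-1})^4/\det(1-K_1)^4$. We conclude with the identity
$\cD(\zeta)=\det(1-K_\zeta)\prod_{m\ge1}(1-\zeta q^m)^2$.
\end{proof}

\section{Periods in a pencil of theta divisors}\label{sec:pencil}

Each $q$-coefficient in Section~\ref{sec:graph} converges for small $t$ and
$z$. We may therefore fix small and very general complex values of $t$ and $z$.

\subsection{Tori with two holes}
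On the torus $\CC/(2\pi i\ZZ+\tau\ZZ)$, with coordinate $v$, consider
\begin{equation}\label{eq:w}
w=e^{-\rho}\,\Theta(v)/\Theta(v+z).
\end{equation}
It is $2\pi i$-periodic, and is multiplied by $p$ under $v\mapsto v+\tau$. By
\cite[Theorem 1.1]{vIOP}, we have
$\varphi_m=\operatorname{Res}_{v=0}(\Theta(v+z)/\Theta(v))^m$ for $m>0$.
Lagrange inversion and the symmetry $v\mapsto-z-v$ then give
\begin{equation}\label{eq:inv}
v=\sum_{m>0}\alpha_mw^m\ \text{ near }0,\qquad
v=-z-\sum_{m<0}\alpha_mw^m\ \text{ near }-z .
\end{equation}

Remove small discs $|w|<r$ and $|w|>1/r$ around these two points. Let $G$ be a
primitive of a holomorphic form on the remaining surface, with no period around
the holes. Denote its periods along $2\pi i$ and $\tau$ by $2\pi i\,\sA(G)$ and
$\sB(G)$. Let $\sum G_m^+w^m$ and $\sum G^-_mw^m$ be its Laurent expansions
along $|w|=r$ and $|w|=1/r$. We write
\[\pr_n(G)=G^{\sgn n}_{-n},\qquad[G]_m=G^+_m-G^-_m.\]
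The $\pr_n(G)$ are the coefficients of the two principal parts.

\begin{lem}\label{lem:sew}
We have
\[
[G]_m=\sA(G)\alpha_m-\sum_nmn^2H_{mn}\pr_n(G),\qquad
\sB(G)=\sA(G)\tau-\sum_nn\alpha_n\pr_n(G).
\]
\end{lem}

\begin{proof}
Let $G_n$ be the integral of the second kind with $\sA(G_n)=0$ and
$\pr_m(G_n)=\delta_{mn}$. Then $G-\sA(G)v-\sum\pr_n(G)G_n$ is holomorphic on
the whole torus and has $\sA=0$, so it is constant. The lemma holds for $v$ by
\eqref{eq:inv}, so we may take $G=G_n$.

By \eqref{eq:inv}, the residue of $G_n\,dv$ is $n\alpha_n$. The bilinear
relation gives $\sB(G_n)=-n\alpha_n$. Write $[G_n]_m=-mn^2H'_{mn}$. It remains
to prove that $H'=H$.

Put $\partial=w\,d/dw$, and take $\tau$-derivatives at fixed $w$. Consider the
integrals of the second kind with $\sA=0$ whose only singularities are simple
poles at the two zeros of $dw/w$. Modulo constants, they form a space of
dimension two. It has the basis $\dot v,\partial v$, for which $\sB$ equals
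$1$ and $0$. It also contains $\partial G_n+nG_n$ and $\dot G_n$. Comparing
the periods $\sB$, we get, modulo constants,
\[
\partial G_n+nG_n=-n^2(\alpha_n\dot v+c_n\partial v),\qquad
\dot G_n=-n^2(\eta_n\dot v+c_n'\partial v)
\]
for some $c_n,c_n'$. Applying $[\ \cdot\ ]_m$ gives
\[(m+n)H'_{mn}=\eta_m\alpha_n+\alpha_mc_n,\qquad
\dot H'_{mn}=\eta_m\eta_n+\alpha_mc'_n.\]
For $m=-n$, the first equation gives $c_n=\eta_n$. By \eqref{eq:H}, it follows
that $H'_{mn}=H_{mn}$ for $m\neq-n$. The second equation then gives
$c_n'=F\alpha_n$, so that $\dot H'_{mn}=\dot H_{mn}$ for all $m,n$. At $t=0$ we
have $G_n=w^{-n}$ up to a constant, so $H'$ vanishes there, as does $H$.
\end{proof}

\subsection{The tree sum}
Let $Y$ be the quotient of $(\CC/2\pi i\ZZ)\times\CC^*$ by
$(v,w)\mapsto(v+\tau,pw)$. For small $q$ and $\mu$, let $C_\mu\subset Y$ be the
zero locus of
\[
\vartheta_\mu(v,w)=\sum_{n\in\ZZ}\big(1+(-1)^n\mu\big)\,
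q^{n(n-1)/2}(-w)^n\,\Theta(v+nz).
\]
Reindexing the sum shows that the maps
\[\sS\colon(v,w)\mapsto(v+z,qw),\qquad(v,w)\mapsto(-z-v,1/w)\]
exchange $C_\mu$ and $C_{-\mu}$. Their composition $(v,w)\mapsto(-v,q/w)$
preserves $C_\mu$.

For $q=0$, the curve is the graph of \eqref{eq:w} with
$e^\rho=(1-\mu)/(1+\mu)$. The torus with two holes inside this graph deforms to
a piece $\Sigma_\mu\subset C_\mu$, holomorphically in $(q,\mu)$. Take $r$
small. For $|q|/r\le|w|\le r$, the term $n=0$ of $\vartheta_\mu$ dominates on a
small circle around $v=0$. So $C_\mu$ contains a \emph{neck} $v=v_\mu(w)$,
which joins the boundary $|w|=r$ of $\Sigma_\mu$ to the image under $\sS$ of the
boundary $|w|=1/r$ of $\Sigma_{-\mu}$.

Since $v_\mu(q/w)=-v_\mu(w)$, the Laurent series $v_\mu$ has no constant term.
Hence the holomorphic form
\[
\omega_\mu=\frac{\partial v}{\partial\mu}\Big|_w\frac{dw}w
=\frac{\partial_\mu\vartheta_\mu}{w\partial_w\vartheta_\mu}\,dv
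\]
has no period around the holes of $\Sigma_\mu$. Let $2\pi i\,\sA(\mu)$ and
$\sB(\mu)$ be its periods, and put $\kappa(\mu)=\sB(\mu)/\sA(\mu)$. At
$q=\mu=0$ we have $\omega_\mu=-2\,dv$, so $\sA(\mu)\neq0$.

\begin{prop}\label{prop:tree}
The function $\kappa$ is even, and $U'''(0)=\kappa''(0)/\sA(0)^2$.
\end{prop}

\begin{proof}
\step{Step 1: solving the tree equations.}
Fill the holes of $\Sigma_\mu$ with discs, using the coordinates $w$ and $1/w$.
We obtain a torus with periods $2\pi i$ and $\hat\tau$. On it, $w$ has one
zero, one pole, and multipliers $1$ and $p$. So $w$ is given by \eqref{eq:w} in
a uniformizing coordinate, for some parameters $(\hat\tau,\hat\rho)$.

The coordinate $v$ of $Y$ restricts to a function on $\Sigma_\mu$ with $\sA=1$
and $\sB=\tau$. We set
\[\sy_n(\mu)=n\pr_n(v),\qquad s(\mu)=\hat\rho-\sum_n\sy_n\hat\eta_n .\]
Since $v$ extends over the neck, we have $\sy_n=O(q^{|n|})$. We may thus
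substitute $\sy$ into the formal series of Section~\ref{sec:alg}.

The second formula of Lemma~\ref{lem:sew} gives
$\tau=\hat\tau-\sum\sy_n\hat\alpha_n$. So \eqref{eq:change} holds with
$\rho=s$. The first formula and \eqref{eq:W} give
\begin{equation}\label{eq:jump}
[v]_m=m^2W_m(\sy;\tau,s).
\end{equation}
The symmetry $(v,w)\mapsto(-z-v,1/w)$ shows that $\mu\mapsto-\mu$ sends
$(\hat\tau,\hat\rho,\sy_n)$ to $(\hat\tau,-\hat\rho,\sy_{-n})$. Hence $s(\mu)$
is odd.

Comparing the expansions at the two ends of the neck, we get
$q^mv^+_m(\mu)=v_m^-(-\mu)$ for $m\ne0$. Equivalently,
\[\pr_n(v)(\mu)=q^{|n|}\big(\pr_n(v)-\sgn(n)\,[v]_{-n}\big)(-\mu).\]
Multiplying by $n$ and using \eqref{eq:jump}, we see that
$\sy^\pm=\sy(\pm\mu)$ solves \eqref{eq:tree} for $s=s(\mu)$.

\step{Step 2: differentiating.}
Let $G$ be a primitive of $\omega_\mu$. Then
$G^\pm_m=\partial_\mu v_m^\pm/m$. By \eqref{eq:jump} and Lemma~\ref{lem:W},
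\[
\pr_n(G)=-\frac{\partial_\mu\sy_n}{n^2},\qquad
[G]_m=\hat\alpha_m\,\partial_\mu s+\sum_nm\hat H_{mn}\,\partial_\mu\sy_n.
\]
Comparing with Lemma~\ref{lem:sew}, we find
\[\sA=\partial_\mu s,\qquad
\sB=\sA\hat\tau+\sum_n\frac{\hat\alpha_n}{n}\,\partial_\mu\sy_n.\]
On the other hand, \eqref{eq:W} gives
\[\frac{d}{d\mu}U(s(\mu))
=\sum_n\frac{\hat\alpha_n}n\,\partial_\mu\sy_n+(\hat\tau-\tau)\sA=\sB-\tau\sA.\]
Thus $U'(s)=\kappa(\mu)-\tau$. The function $U'=\mathcal F''/2$ is even and
$s(\mu)$ is odd, so $\kappa$ is even. Differentiating twice at $0$ gives the
formula.
\end{proof}

\subsection{The determinant}

\begin{prop}\label{prop:det}
We have $\cD(-1)/\cD(1)=-\sA(0)/2$.
\end{prop}

\begin{proof}
On $C_0$, consider the holomorphic forms
\[
\varpi_n=q^{n(n-1)/2}\,\frac{(-w)^n\Theta(v+nz)}{w\partial_w\vartheta_0}\,dv,
\qquad n\in\ZZ.
\]
They satisfy $\sS^*\varpi_n=\varpi_{n+1}$, and
\[\sum\varpi_n=0,\qquad\sum n\varpi_n=dv,\qquad\sum(-1)^n\varpi_n=\omega_0.\]
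By the first property, the period of $\varpi_n$ around a hole of $\Sigma_0$
does not depend on $n$. It is divisible by $q^{n(n-1)/2}$ for all $n$, so it
vanishes. Let $2\pi i\,\sA_n$ be the period of $\varpi_n$ along $2\pi i$, and
put
\[\mathcal P(\zeta)=\frac1{\zeta-1}\sum_n\sA_n\zeta^n.\]
Then $\mathcal P(1)=1$ and $\mathcal P(-1)=-\sA(0)/2$. It suffices to show that
$\cD/\mathcal P$ does not depend on $\zeta$. We work over the valued field
$\CC((q))$.

\step{Step 1: valuations.}
At $q=0$ we have
\begin{equation}\label{eq:lead}
q^{-n(n-1)/2}\varpi_n=-(-w)^n\,\frac{\Theta(v+nz)}{\Theta(v)}\,dv.
\end{equation}
For $t=0$, its period along $2\pi i$ is $-(-1)^n2\pi i$, as one sees by letting
$\operatorname{Re}v\to\infty$. So for very general $(t,z)$, the valuation of
$\sA_n$ is exactly $n(n-1)/2$. The $\zeta^k$-coefficient of $\mathcal P$ is
$\sum_{n>k}\sA_n=-\sum_{n\le k}\sA_n$, of valuation exactly $|k|(|k|+1)/2$. By
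the Newton polygon, the zeros of $\mathcal P$ are simple, lie in $\CC((q))$,
and have non-zero valuation.

Expanding \eqref{eq:det} in principal minors shows that the
$\zeta^k$-coefficient of $\cD$ has valuation at least $|k|(|k|+1)/2$.

\step{Step 2: zeros.}
Let $\mathcal P(\zeta)=0$. The sum $\varpi=\sum\zeta^n\varpi_n$ converges
$q$-adically. It is non-zero: indeed, it equals
$\sum_{n\ne1}(\zeta^n-\zeta)\varpi_n$, and the forms \eqref{eq:lead} with
$n\ne1$ are linearly independent, as their pole orders at $0$ and $-z$ show.

Let $G$ be a primitive of $\varpi$, and put $\gamma_n=-n^2\pr_n(G)$. Each
$q$-coefficient of $G$ has finite principal parts, so $\gamma_n\to0$. We have
$\sA(G)=0$. Lemma~\ref{lem:sew}, applied to each $\varpi_n$ and summed, gives
$[G]_m=\sum_nm\hat H_{mn}\gamma_n$. In particular $\gamma\neq0$.

The relation $\sS^*\varpi=\zeta^{-1}\varpi$ gives $q^mG^+_m=\zeta^{-1}G^-_m$ for
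$m\neq0$. This can be rewritten as
\[\gamma_m=\zeta^{-\sgn m}q^{|m|}\Big(\gamma_m-|m|^3\sum_n\hat H_{-m,n}\gamma_n\Big).\]
The right side is a completely continuous operator on the space of null
sequences. The Fredholm determinant $\det(1-M)$ of such an operator $M$
vanishes when $M$ has a non-zero fixed vector \cite{Se}. Hence $\cD(\zeta)=0$.

\medskip

It follows that $\cD/\mathcal P$ is a Laurent series converging for all
$\zeta\neq0$. By Step 1, its Gauss norm is at most $1$ at every radius. So it
is constant.
\end{proof}

\section{The Igusa formula}\label{sec:main}

\begin{theo}\label{theo:main}
For $X=(A\times E)/\ZZ_2$, we have
\[Z=-\prod_{\delta'_2=1}\theta_\delta^2\Big/\prod_{\delta'_2=0}\theta_\delta^2.\]
For every effective $\beta\ne0$, we have
$\sN_{g,\beta,d}=\sum_{k|\beta}k^{2g-3}\,\sN_{g,\beta^2/2k^2,d}$.
\end{theo}

\begin{proof}
By Propositions~\ref{prop:graph}, \ref{prop:tree} and~\ref{prop:det},
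\begin{equation}\label{eq:wronskian}
Z=\frac{\sA(0)^2\kappa''(0)}{16}
=\frac18\Big(\sA\frac{d\sB}{d(\mu^2)}-\sB\frac{d\sA}{d(\mu^2)}\Big)\Big|_{\mu=0}.
\end{equation}
In particular, $Z$ converges for small $q$. We fix a small $q\neq0$. We write
$\doteq$ for equality up to a factor in a countable set which does not depend
on $(t,z,q)$.

\step{Step 1: algebraic form of the pencil.}
The quotient $Y/\sS$ is the principally polarized abelian surface with period
matrix $\frac1{2\pi i}\left(\begin{smallmatrix}\tau&z\\ z&\log q\end{smallmatrix}\right)$.
Its theta divisor $C=C_0/\sS$ is the smooth curve of genus two formed by
$\Sigma_0$ and the neck. Let $\gamma$ be the $2$-torsion point acting by
$w\mapsto-w$. The parameter of the pencil is the function
$\mu=-\vartheta_0(v,w)/\vartheta_0(v,-w)$ on $Y$. Its square descends to
$Y/\sS$, has divisor $2C-2(C+\gamma)$, and is inverted by the translation by
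$\gamma$.

Choose an equation
\[C\colon\ y^2=x\prod_{j=1}^4(x-e_j),\qquad e_1e_2e_3e_4=1,\]
such that $\gamma=[0]-[\infty]$. Identify $Y/\sS$ with $\Pic^2(C)$ so that the
theta divisor is $C+[0]$. On pairs of points $(x_1,y_1),(x_2,y_2)$, the
function $\nu=x_1x_2$ has the same divisor as $\mu^2$. It is also inverted by
$\gamma$. Indeed, a function $y-x(c_1x+c_0)$ vanishes at $[0]$ and at four
other points, whose $x$-coordinates have product $1$. Hence $\mu^2=\pm\nu$.

Put $\xi=x_1+x_2$ and $\lambda=y_1y_2/\sqrt\nu$. Then $C_\mu$ maps to the
elliptic curve
\[\lambda^2=\prod_{j=1}^4(\xi-r_j),\qquad r_j=e_j+\nu/e_j.\]
Let $\Pi$ be the matrix of periods of $dx/y$ and $x\,dx/y$ along the two cycles
$v\mapsto v+2\pi i$ and $\log w\mapsto\log w+2\pi i$. We have
\[
d\mu\wedge\omega_\mu=dv\wedge\frac{dw}w
\doteq\frac{(x_1-x_2)\,dx_1\wedge dx_2}{y_1y_2\det\Pi}
=\frac{d\xi\wedge d\nu}{\sqrt\nu\,\lambda\det\Pi}.
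\]
So $\omega_\mu\doteq(\det\Pi)^{-1}d\xi/\lambda$.

\step{Step 2: the Wronskian.}
We apply the bilinear relation to $d\xi/\lambda$ and its $\nu$-derivative
$\frac12\sum_j\frac{\partial_\nu r_j}{\xi-r_j}\frac{d\xi}{\lambda}$, which has
double poles at the $r_j$. It shows that the Wronskian of two periods of
$d\xi/\lambda$ is a universal constant, times the intersection number of the
two cycles, times
\[\sum_j\frac{\partial_\nu r_j}{\prod_{i\ne j}(r_j-r_i)}.\]
At $\nu=0$ this sum is $-1$, by the residue theorem for
$1/\big(x\prod(x-e_j)\big)$. So \eqref{eq:wronskian} gives
\[Z\doteq(\det\Pi)^{-2}.\]

\step{Step 3: theta constants.}
Even characteristics correspond to splittings of the six branch points into two
triples. By Thomae's formula \cite[Chapter IIIa, Section 8]{Mu84},
$\theta_\delta^4\doteq(\det\Pi)^2$ times the product of the differences of the
finite branch points lying in a common triple.

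The point $\gamma$ has characteristic $\delta'=(0,0)$, $\delta''=(0,1)$. So
$\delta_2'=1$ exactly when $\delta+\gamma$ is odd, that is, when $0$ and
$\infty$ lie in the same triple. With $V=\prod_{i<j}(e_i-e_j)$, and using
$\prod e_j=1$, we find
\[
\prod_{\delta_2'=1}\theta_\delta^4\doteq(\det\Pi)^8V^2,\qquad
\prod_{\delta_2'=0}\theta_\delta^4\doteq(\det\Pi)^{12}V^2.
\]
So the ratio of $Z$ to the theta quotient takes countably many values at very
general points. It is meromorphic in $(t,z,q)$, and hence constant.

To find the constant, we compare the coefficients of $qt^0$. By
Lemma~\ref{lem:mult}, the $q$-coefficient of $Z$ comes from a single edge and
equals $-16\,\Theta(z)^2$. The four theta constants in the numerator have
leading terms
\[2q^{1/8},\quad2q^{1/8},\quad2(tq)^{1/8}(p^{1/4}+p^{-1/4}),\quad
-2(tq)^{1/8}(p^{1/4}-p^{-1/4}).\]
In the denominator, four have leading term $1$ and two have leading term
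$2t^{1/8}$. The quotient therefore starts with $16q\,(p^{1/2}-p^{-1/2})^2$, and
the constant is $-1$.

\step{Step 4: imprimitive classes.}
The classes of the graphs of $\pm1$ are invariant under $SL(H_1(A,\CC))$. For
$\beta^2>0$, Propositions~\ref{prop:trace} and~\ref{prop:imprim} thus express
the series of $\beta$ as the sum over $k|\beta$ of $1/k$ times a primitive
series evaluated at $ku$. This is the stated formula.

For $\beta^2=0$, all vertices in Lemma~\ref{lem:mult} are univalent, so only
the graphs with one edge contribute. The second formula of
Proposition~\ref{prop:imprim}, with $n=2$, then gives the same result.
\end{proof}

\end{document}
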